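\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ba}{\mathbf a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Relativistic eigenfunctions at collisions]{The eigenfunctions of relativistic atoms and molecules have complete asymptotic expansions at all collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study $N$-electron molecules in the pseudorelativistic model and in the no-pair Dirac--Coulomb model of Brown and Ravenhall, for all subcritical nuclear charges. We prove that every eigenfunction has a complete expansion in powers and logarithms at every collision, however many particles take part. The terms lie in finite-dimensional spaces which do not depend on the state, and the expansions hold jointly at nested collisions.
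\end{abstract}
\maketitle

\section{Introduction and results}

Fournais and S{\o}rensen \cite{FS} showed that the one-electron density of a pseudorelativistic molecule is smooth away from the nuclei, although the wave function can be unbounded. Their argument differentiates the wave function along its singularities, and leaves open what these singularities are. Here we describe their structure to all orders.

For the Schr\"odinger operator the question goes back to Fock's series for helium \cite{Fock} and to Kato's cusp condition \cite{Kato}. See \cite{FHHS1} for the optimal Jastrow factor, \cite{FHHS2} for the structure at two-particle collisions, and \cite{ACN,AMN} for weighted estimates on the blown-up configuration space. These works rely on the locality of the Laplacian. A relativistic kinetic energy is non-local, so that it couples each collision to all the others, and it has the same order as the Coulomb potential. The relativistic results known to us, apart from \cite{FS}, concern one-particle equations. They give the leading singularity at a nucleus \cite{FF,JKS}, and the analyticity of Hartree--Fock orbitals away from it \cite{DFSS}. For interacting electrons we know of no description of the wave function at a collision, even of two particles.

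Let $R_1,\dots,R_L\in\R^3$ be distinct, let $Z_1,\dots,Z_L,\alpha>0$, and put $\omega(p)=\sqrt{p^2+m^2}$, $p_j=-i\nabla_j$. Up to the constant $Nm$, the Hamiltonian is
\begin{equation}\label{eq:H}
 \mathbf H=\sum_{j=1}^N\Big\{\omega(p_j)-\sum_{\ell=1}^L\frac{Z_\ell\alpha}{|x_j-R_\ell|}\Big\}+\sum_{i<j}\frac{\alpha}{|x_i-x_j|}\,.
\end{equation}
We consider two models.
\begin{itemize}
\item[(C)] The \emph{pseudorelativistic} (Chandrasekhar) model is the form \eqref{eq:H} in $L^2(\R^{3N})$, possibly with spin. Here $m\ge0$ and $Z_\ell\alpha<2/\pi$.
\item[(BR)] The \emph{no-pair} model is the form \eqref{eq:H} restricted to the range of $\prod_jP(p_j)$ in $L^2(\R^3;\C^4)^{\otimes N}$, where
\[
 P(p)=\frac12+\frac{\boldsymbol\alpha\cdot p+\beta m}{2\omega(p)}
\]
is the positive spectral projection of the free Dirac operator. Here $m>0$ and $Z_\ell\alpha<\kappa_*:=2/(\pi/2+2/\pi)$.
\end{itemize}
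An \emph{eigenfunction} is an element $\psi\in H^{1/2}(\R^{3N})$ of the Hilbert space of the model which solves $\mathbf H\psi=E\psi$ in the form sense. No symmetry is required, so antisymmetric eigenfunctions are included. The eigenvalue may be embedded.

For $x\in\R^{3N}$ we write $|x|=\max_j|x_j|$, and $B=\{|x|<1\}$. For $\ba\in\R^{3N}$, let $\delta(\ba)$ be the minimum of $1$ and of all \emph{non-zero} distances between the points $a_1,\dots,a_N,R_1,\dots,R_L$. A function $\Phi\in L^2_{\rm loc}(\R^{3N})$ is \emph{quasi-homogeneous of degree} $\gamma\in\C$ if $(x\cdot\nabla-\gamma)^n\Phi=0$ for some $n$, that is, if
\[
 \Phi(x)=|x|^\gamma\sum_{l<n}\phi_l(x/|x|)\log^l|x|\,.
\]
Our main result is the following relativistic Fock expansion.

\begin{thm}\label{thm:main}
Fix one of the two models and $N,m,\alpha,Z_1,\dots,Z_L$, and put $b=3N/2+1$. There are a set $\Gamma\subset\C$, with finitely many points in each half-plane $\{\re\gamma\le s\}$, and finite-dimensional spaces $\cP_\gamma$, $\gamma\in\Gamma$, of quasi-homogeneous functions of degree $\gamma$, with the following property.

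For all nuclear positions, every eigenfunction $\psi$ and every $\ba\in\R^{3N}$, there are unique $\Phi_{\gamma,\ba}\in\cP_\gamma$ such that, for all $s>0$ and $0<\lambda\le\delta=\delta(\ba)$,
\begin{equation}\label{eq:main}
 \Big\|\psi(\ba+\lambda\,\cdot)-\sum_{\re\gamma\le s}\Phi_{\gamma,\ba}(\lambda\,\cdot)\Big\|_{L^2(B)}\le C\Big(\frac\lambda\delta\Big)^{s}\delta^{-b}\,\|\psi\|_2\,.
\end{equation}
The constant depends on $s$ and on a bound for $|E|$, but not on $\ba$ or on the nuclear positions.
\end{thm}

Every neighbourhood of a many-particle collision contains collisions of fewer particles. Our second result describes all of these at once, pointwise and with derivatives.

Let $\mathcal D$ be the set of the affine maps $x\mapsto x_i-x_j$ ($i<j$) and $x\mapsto x_j-R_\ell$, and let $\Sigma$ be the union of their zero sets. A \emph{collision plane} is $\R^{3N}$ or a non-empty intersection of such zero sets. For a collision plane $Y$, let $\vec Y$ be the parallel vector space and $Y^\circ$ the set of points of $Y$ which lie in no smaller collision plane. Consider a chain of collision planes
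\[
 Y_0\subsetneq Y_1\subsetneq\dots\subsetneq Y_k=\R^{3N},\qquad k\ge1 .
\]
For $i\geq1$, let $\Omega_i$ be the set of $y\in\vec Y_i$ such that $f'(y)\ne0$ for each $f\in\mathcal D$ which vanishes on $Y_{i-1}$ but not on $Y_i$; here $f'$ is the linear part of $f$. For $y\in\Omega:=Y_0^\circ\times\Omega_1\times\dots\times\Omega_k$ put
\begin{equation}\label{eq:Psi}
 \Psi(t,y)=\psi\big(y_0+t_1y_1+t_1t_2\,y_2+\dots+t_1\cdots t_k\,y_k\big)\,.
\end{equation}

\begin{thm}\label{thm:joint}
Let $\psi$ be an eigenfunction in either model.
\begin{enumerate}
\item[(i)] $\psi$ is smooth outside $\Sigma$, and $|\partial^\beta\psi(x)|\le C_\beta\,\delta(x)^{-b-|\beta|}$ there.
\item[(ii)] For each chain and each open $\Omega'\Subset\Omega$ there is $t_*>0$ such that, for every $s>0$, the function $\Psi$ on $(0,t_*]^k\times\Omega'$ is a finite sum of terms
\[
 \prod_{i\in I}t_i^{\gamma_i}\log^{l_i}t_i\ \prod_{i\notin I}t_i^{s}\ \ c\big((t_i)_{i\notin I},y\big),\qquad I\subset\{1,\dots,k\}.
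\]
Here $\gamma_i\in\Gamma$, $\re\gamma_i\le s$, and $c$ is smooth and bounded together with all its derivatives by $\partial_y$ and $t_i\partial_{t_i}$.
\item[(iii)] For each collision plane $Y$ and each $\gamma\in\Gamma$, the map $\ba\mapsto\Phi_{\gamma,\ba}\in\cP_\gamma$ is smooth on $Y^\circ$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:1}\
\begin{enumerate}
\item[(i)] In a basis of the spaces $\cP_\gamma$, the expansion reads
\[
 \psi(\ba+x)\sim\sum_\nu c_\nu(\ba)\,\Phi_\nu(x),\qquad c_\nu\in C^\infty(Y^\circ),
\]
where only the scalars $c_\nu$ depend on the state. This is the form of an operator product expansion \cite{Wil}. For Coulomb wave functions, its first terms have been derived by formal or perturbative arguments in \cite{HBZ,HJY1,HJY2}.
\item[(ii)] Take $y_i$, $i\ge1$, to be unit vectors orthogonal to $\vec Y_{i-1}$. Then $(t,y)$ are coordinates at a corner of the space obtained by blowing up all collision planes. Theorem~\ref{thm:joint} thus says that $\psi$ is polyhomogeneous on this space, in the sense of \cite{Mel}.
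\item[(iii)] The exponents are not integers in general. For $N=L=1$ and $m>0$ in model (C), the ground state is comparable to $|x-R_1|^{-\sigma}$ near the nucleus, where $(1-\sigma)\tan(\pi\sigma/2)=Z_1\alpha$ \cite{JKS}. Our proof obtains $\Gamma$ from the eigenvalues of an explicit operator, but does not give it in closed form. We do not claim that the expansions converge, and we do not treat the critical charges.
\item[(iv)] Both theorems are special cases of Theorem~\ref{thm:abstract}, which also allows the Breit interaction.
\end{enumerate}
\end{remark}

\noindent{\bf Notation.} We use the norm $\max_e|u_e|$ on every product of copies of $\R^3$. Norms without a subscript on operators are operator norms.

\section{The abstract theorem}

The proof uses only the homogeneity of the potentials and one elliptic estimate. Let $\psi\in H^{1/2}(\R^{3N};\C^d)$ solve, in $H^{-1/2}$,
\begin{equation}\label{eq:abs}
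 \sum_j\omega(p_j)\psi+\sum_{j,\ell}P_jV_{j,\ell}(x_j-R_\ell)\psi+\sum_{i<j}P_iP_jW_{i,j}(x_i-x_j)\psi=E\psi\,.
\end{equation}
Here either $P_j=1$ for all $j$ and $m\ge0$, or $P_j=P(p_j)$ for all $j$, $d=4^N$ and $m>0$. We write $P_j^0$ for $P_j$ with $m=0$.

A \emph{cluster decomposition} is a partition of the set of electrons and nuclei in which no cluster contains two nuclei. To it we attach the massless operator
\begin{equation}\label{eq:L}
 \cL=\sum_j|p_j|+\sum_{j\sim\ell}P_j^0V_{j,\ell}(x_j)+\sum_{i<j,\ i\sim j}P^0_iP^0_jW_{i,j}(x_i-x_j)\,,
\end{equation}
where $\sim$ means `in the same cluster'.

\begin{assump}\label{as}\
\begin{enumerate}
\item[(i)] The $d\times d$ matrices $V_{j,\ell}$ and $W_{i,j}$ are smooth on $\R^3\setminus\{0\}$ and homogeneous of degree $-1$.
\item[(ii)] For every cluster decomposition and all $f\in H^{1/2}$,
\[
 \|f\|_{H^{1/2}}\le C\|(\cL+1)f\|_{H^{-1/2}}\,.
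\]
\end{enumerate}
\end{assump}

Recall Kato's inequality $|x|^{-1}\le\frac\pi2|p|$ on $\R^3$ (see \cite{Her}). By it and (i), all terms in \eqref{eq:abs} and \eqref{eq:L} are bounded from $H^{1/2}$ to $H^{-1/2}$.

\begin{thm}\label{thm:abstract}
Under Assumption~\ref{as}, the conclusions of Theorems~\ref{thm:main} and~\ref{thm:joint} hold for the solutions of \eqref{eq:abs}.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:joint}, given Theorem~\ref{thm:abstract}]
In model (C), Assumption~\ref{as}(ii) follows from Kato's inequality, since the repulsion is positive and each electron in \eqref{eq:L} sees at most one nucleus.

In model (BR) we have $P_k\psi=\psi$, and $P_k$ commutes with every potential not involving electron $k$. So $\psi$ solves \eqref{eq:abs}. For $J\subset\{1,\dots,N\}$ let $\Pi_J=\prod_{j\in J}P_j^0\prod_{j\notin J}(1-P_j^0)$. Then $\Pi_J\cL\,\Pi_{J'}=0$ unless $J'\subset J$, and $\Pi_J\cL\,\Pi_J$ contains only potentials whose electrons belong to $J$. By \cite{EPS},
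\begin{equation}\label{eq:EPS}
 \kappa_*\langle f,|x|^{-1}f\rangle\le\langle f,|p|f\rangle\quad\text{if } f=P^0f\in H^{1/2}(\R^3;\C^4).
\end{equation}
Hence $\Pi_J\cL\,\Pi_J\ge c\,\Pi_J\sum_j|p_j|$ with $c>0$, and
\[
 \|\Pi_Jf\|_{H^{1/2}}\le C\|(\cL+1)f\|_{H^{-1/2}}+C\sum_{J'\subsetneq J}\|\Pi_{J'}f\|_{H^{1/2}}\,.
\]
Induction on $|J|$ gives (ii).
\end{proof}

\begin{remark}
The Coulomb--Breit interaction satisfies $W_{i,j}(z)\ge-\alpha/|z|$. By \eqref{eq:EPS}, the same proof covers it whenever $\alpha(\max_\ell Z_\ell+\frac{N-1}2)<\kappa_*$. For the physical value of $\alpha$ this includes all neutral atoms with $Z\le83$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
We use Proposition~\ref{prop:scale} below. The dilations act continuously on its finite-dimensional space $\cQ$. So $\cQ$ is the direct sum of the generalized eigenspaces of $x\cdot\nabla$, and these consist of quasi-homogeneous functions. A sum of such functions which is $O(\lambda^s)$ has no component of degree $\gamma$ with $\re\gamma<s$. Therefore the component $\Phi_{\gamma,\ba}$ of degree $\gamma$ of $\Phi$ is the same for all $s>\re\gamma$.

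Let $\cP_\gamma$ be the smallest dilation invariant space containing all the $\Phi_{\gamma,\ba}$, for all $\psi$, $\ba$ and nuclear positions, and let $\Gamma=\{\gamma\mid\cP_\gamma\ne0\}$. The spaces $\cP_\gamma$ with $\re\gamma<s$ lie in $\cQ$, which gives the finiteness statements. To get \eqref{eq:main}, apply the proposition with an exponent larger than $s$, and estimate the components with $\re\gamma>s$ by \eqref{eq:prop1}.

This proves the conclusion of Theorem~\ref{thm:main}. That of Theorem~\ref{thm:joint} is deduced from it in Section~\ref{sec:nested}.
\end{proof}

\section{The change of scale}\label{sec:scale}

We first explain the idea. For a local, dilation invariant elliptic equation, the map $f\mapsto f(\cdot/\Lambda)$ is compact on the solutions in a ball. Its spectral decomposition gives the expansion at the centre; compare \cite{Kon}. In our case the restriction of $\psi$ to a ball satisfies no closed equation.

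We therefore split each kernel into a short-range and a long-range part, as in the renormalization group \cite{Pol}. The long-range parts produce averages of $\psi$ over translations of groups of electrons, which we index by diagrams. Together these averages satisfy an infinite system of equations, each of them elliptic and of finite range. A change of scale acts linearly on the whole family. Diagrams with many edges are strongly contracted, by power counting. On the finitely many others, ellipticity gives compactness up to a small error.

\begin{prop}\label{prop:scale}
For a set of arbitrarily large numbers $s$ there is a finite-dimensional, dilation invariant space $\cQ\subset L^2_{\rm loc}$ with the following property. For all nuclear positions, all solutions $\psi$ of \eqref{eq:abs} and all $\ba$, there is $\Phi\in\cQ$ such that, with $\delta=\delta(\ba)$,
\begin{align}
 \|\Phi(\delta\,\cdot)\|_{L^2(B)}&\le C\delta^{-b}\|\psi\|_2\,,\label{eq:prop1}\\
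 \|\psi(\ba+\lambda\,\cdot)-\Phi(\lambda\,\cdot)\|_{L^2(B)}&\le C(\lambda/\delta)^s\delta^{-b}\|\psi\|_2\,,\quad 0<\lambda\le\delta.\label{eq:prop2}
\end{align}
The constant is uniform in $\ba$, in the nuclear positions, and in bounded $E$.
\end{prop}

The proof occupies the rest of this section. Let $\|\psi\|_2=1$. Fix an integer $M>b+2$. Two large numbers $\Lambda\ge2$ and $\Theta\geq1$ will be chosen later, in this order.

We call the distinct points among $a_1,\dots,a_N,R_1,\dots,R_L$ the \emph{pins}. They define a cluster decomposition, and we label them by its clusters. The spaces and operators below depend on $\ba$ and the $R_\ell$ only through this decomposition. As there are finitely many decompositions, we may fix one.

For $0<\lambda\le1$, the function $\psi_\lambda=\psi(\lambda\,\cdot)$ solves \eqref{eq:abs} with mass $\mu=\lambda m$, energy $\lambda E$ and nuclei at $R_\ell/\lambda$. For $\nu=(r,l,c)$ with integers $0\le l,c\le r\le M$, put
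\[
 \theta_\nu(\lambda)=\lambda^r(\log\lambda)^lE^c .
\]
We call a family of bounded operators $T(\lambda)$ \emph{classical} if
\[
 T(\lambda)=\sum_\nu\theta_\nu(\lambda)T_\nu+O(\lambda^M),
\]
with $T_\nu$ independent of $\lambda$ and $E$. We write $T(0)=T_{(0,0,0)}$. Products of classical families are classical.

\medskip\noindent{\bf Diagrams.}
We use finitely many scalar kernels $k(z;\mu)$ on $\R^3$, each with a \emph{degree} $d_k$:
\begin{itemize}
\item the convolution kernel of $\omega(p)$ with mass $\mu$, of degree $4$;
\item if $P_j\ne1$, the entries of the kernel of $P(p)$ with mass $\mu$, of degree $3$;
\item the entries of the potentials, of degree $1$.
\end{itemize}
The first two kinds are \emph{jump kernels}. Their properties are listed in Lemma~\ref{lem:kernels}. Fix $\chi\in C_0^\infty(\{|z|<1\})$ with $\chi=1$ for $|z|\le1/2$.

A \emph{diagram} $G$ consists of the following data:
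\begin{itemize}
\item a finite set of vertices which contains the pins, the other vertices being called \emph{free};
\item a map $\pi$ from $\{1,\dots,N\}$ to the vertices;
\item a set $\cE$ of $n(G)$ edges $e$, each with ends $e^+,e^-$ and with one of the kernels, $k_e$, of degree $d_e$.
\end{itemize}
Loops and multiple edges are allowed. We put
\[
 \deg G=\sum_ed_e-3\,\#\{\text{free vertices}\}.
\]
A \emph{reduction} of $G$ is obtained by dividing the vertices into classes, with all pins in one class, collapsing each class to a vertex, and deleting the edges inside the classes. We call $G$ \emph{admissible} if
\begin{itemize}
\item[(a)] every free vertex is joined to a pin by a path of jump edges, and
\item[(b)] $n(G')\le3\deg G'$ for every reduction $G'$ of $G$.
\end{itemize}
Applying (b) to the reduction which only collapses the pins, and using $d_e\ge1$, we get
\begin{equation}\label{eq:deg}
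 \deg G\ge n(G)/3\qquad\text{for admissible }G.
\end{equation}
By (a) there are at most $n(G)$ free vertices. We number the edges and the free vertices, renumbering tacitly when needed. There are then finitely many admissible diagrams with a given number of edges.

If $y$ assigns a point $y_v\in\R^3$ to each vertex, we write $y_\pi=(y_{\pi(1)},\dots,y_{\pi(N)})$, $y_e=y_{e^+}-y_{e^-}$ and $y_\cE=(y_e)_{e\in\cE}$. For $G$ satisfying (a), $x\in\R^{3N}$ and $u\in(\R^3)^\cE$, define
\begin{equation}\label{eq:F}
 F_G[f](x,u)=\int f(x+y_\pi)\prod_{e\in\cE}\big((1-\chi)k_e\big)(u_e+y_e;\mu)\prod_{v\text{ free}}dy_v\,,
\end{equation}
where $y_v=v/\lambda$ if $v$ is a pin. By (a) and Lemma~\ref{lem:kernels}(ii), the product of kernels is integrable: integrate along a spanning forest of jump edges. So \eqref{eq:F} is a convergent integral of translates of $f$ in any Sobolev space, and it is smooth in $u$.

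We put $F_G^\lambda=F_G[\psi_\lambda]$, and we let $\Xi(\lambda)=(F_G^\lambda)_{G\text{ admissible}}$. For the diagram $G_0$ with no edges, no free vertices and $\pi(j)=a_j$,
\begin{equation}\label{eq:G0}
 F^\lambda_{G_0}(x)=\psi(\ba+\lambda x)\,.
\end{equation}

To treat both kinds of potential together, we let the index $i$ also stand for a nucleus $\ell$. In that case $x_i=0$, $P_i=1$, $\pi(i)=R_\ell$ and $W_{i,j}(z)=V_{j,\ell}(-z)$. We need three operations on diagrams.
\begin{itemize}
\item $G^j$: add a free vertex $v$ and a jump edge with $e^+=\pi(j)$, $e^-=v$, and then redefine $\pi(j)=v$. For a set $I$ of electrons, $G^I$ is the result of doing this for each $j\in I$.
\item $G+ij$: add a potential edge with $e^+=\pi(i)$, $e^-=\pi(j)$.
\item $G/ij$: identify the vertices $\pi(i)\ne\pi(j)$, at least one of which is free, and keep all edges.
\end{itemize}

\begin{lemma}\label{lem:adm}
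Let $G$ be admissible. Then $G^j$ is admissible if the new edge has degree $4$. If $I\subset\{i,j\}$, then $G^I+ij$ is admissible, and so is $G^I/ij$ whenever it is defined.
\end{lemma}

\begin{proof}
Property (a) is clear. Every reduction of $G^I/ij$ is a reduction of $G^I+ij$, so it suffices to consider $G^j$ and $G^I+ij$. A reduction of one of these restricts to a reduction of $G$. Let $h$ be the number of classes which contain only new vertices. Let $n'\le3$ be the number of new edges which survive, and $d'$ the sum of their degrees. We must show that $n'\le3(d'-3h)$.

If $h=0$, this holds because $d'\ge n'$. Let $h\ge1$. The jump edge of each vertex in these $h$ classes survives, so $d'\ge3h$, and it suffices to exclude equality. For $G^j$ we have $d'=4$ and $h=1$. For $G^I+ij$, equality would force each of the $h$ classes to be a single vertex, and no further new edge to survive. But then the new potential edge joins such a vertex to a different one, so it does survive.
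\end{proof}

\noindent{\bf The Banach space.}
Let $F(x,u)$ be a function such that $u\mapsto F(\cdot,u)\in L^2_{\rm loc}$ has continuous derivatives $\partial_u^\beta$ whenever $|\beta_e|\le M$ for every edge $e$. Taking suprema over these $\beta$ and over all $x,u$, we put
\begin{align*}
 \|F\|_0&=\sup\,\|\partial_u^\beta F(x+\cdot,u)\|_{L^2(B)}\,,\\
 \|F\|_M&=\sup\,(1+|x|+|u|)^{-M}\|\partial_u^\beta F(x+\cdot,u)\|_{L^2(B)}\,.
\end{align*}
For a family $\Xi=(F_G)$ indexed by the admissible diagrams, let
\[
 \|\Xi\|_0=\sup_G\Theta^{-n(G)}\|F_G\|_0\,,\qquad\|\Xi\|_M=\sup_G\Theta^{-n(G)}\|F_G\|_M\,.
\]
Let $\cB$ be the Banach space of families with $\|\Xi\|_M<\infty$. Define
\[
 (D\Xi)_G(x,u)=\Lambda^{-\deg G}F_G(x/\Lambda,u/\Lambda)\,.
\]
By \eqref{eq:deg}, in both norms $D$ multiplies the norm of the component $G$ by at most $\Lambda^{3N/2-n(G)/3}$.

\begin{lemma}\label{lem:zoom}
For given $\Lambda\ge2$ and large $\Theta$, we have $\|\Xi(\lambda)\|_0\le C\lambda^{-b}$ for $0<\lambda\le1$. Moreover, there is a classical family $S(\lambda)$ on $\cB$, with $\|S(0)\|\le\Lambda^{-M}$, such that for $0<\lambda\le\delta$
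\begin{equation}\label{eq:zoom}
 \big\|\Xi(\lambda/\Lambda)-(D+S(\lambda))\,\Xi(\lambda)\big\|_M\le C(\lambda/\delta)^M\lambda^{-b}.
\end{equation}
\end{lemma}

\begin{proof}
Put $h_e(z)=(\chi(z)-\chi(\Lambda z))\,k_e(z;\mu)$. This is a smooth function supported in $\{1/(2\Lambda)\le|z|\le1\}$. By Lemma~\ref{lem:kernels}(i),
\[
 \big((1-\chi)k_e\big)(\Lambda z;\mu/\Lambda)=\Lambda^{-d_e}\big\{\big((1-\chi)k_e\big)(z;\mu)+h_e(z)\big\}.
\]
We substitute $y\to\Lambda y$ in $F_G^{\lambda/\Lambda}$ and multiply out. This gives
\begin{equation}\label{eq:sumS}
 F_G^{\lambda/\Lambda}(x,u)=\Lambda^{-\deg G}\sum_{S\subset\cE}T_S(x/\Lambda,u/\Lambda),
\end{equation}
where $T_S$ is $F^\lambda_G$ with $(1-\chi)k_e$ replaced by $h_e$ for $e\in S$. The term $S=\emptyset$ is $(D\Xi(\lambda))_G$.

For $S\ne\emptyset$, fix a maximal forest $S'\subset S$ in which no tree contains two pins; isolated vertices count as trees. Choose a root in each tree, taking the pin if there is one. Let $G/S$ be obtained by collapsing each tree to its root and deleting the edges in $S$. By maximality, each $e\in S\setminus S'$ has both ends in one tree, or joins two trees which contain pins. Hence $G/S$ satisfies (a). Its reductions are reductions of $G$, so it is admissible.

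Write $y_v=y_{\text{root of }v}+z_v$, with $z_v=0$ at the roots. Then
\begin{equation}\label{eq:TS}
 T_S(x,u)=\int\prod_{e\in S}h_e(u_e+z_e+c_e)\;F^\lambda_{G/S}\big(x+z_\pi,(u_e+z_e)_{e\notin S}\big)\,dz\,.
\end{equation}
Here $c_e=0$, unless $e$ joins two different trees, in which case $|c_e|\ge\delta/\lambda$. We call $S$ \emph{regular} if the second case does not occur.

We can take $(z_e)_{e\in S'}$ as integration variables, and each of them is confined to a ball $|u_e+z_e|\le1$. In particular $|z_v|\le|S'|(1+|u|)$. So the weight $1+|x|+|u|$ increases by at most a factor $1+3|S|\le4^{|S|}$ in the argument of $F^\lambda_{G/S}$. A derivative in $u_e$ falls on $h_e$ if $e\in S$, and on $F^\lambda_{G/S}$ otherwise. Thus, in both norms,
\[
 \|T_S\|\le C_\Lambda^{|S|}\|F^\lambda_{G/S}\|\le(C_\Lambda/\Theta)^{|S|}\,\Theta^{n(G)}\|\Xi(\lambda)\|\,.
\]
The terms with $S\neq\emptyset$ in \eqref{eq:sumS} therefore define an operator whose norm is at most
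\begin{equation}\label{eq:small}
 \sup_{n\ge0}\ \Lambda^{3N/2-n/3}\big((1+C_\Lambda/\Theta)^n-1\big).
\end{equation}
This is less than $\Lambda^{-M}$ if $\Theta$ is large.

It follows that $\|\Xi(\lambda/\Lambda)\|_0\le(\Lambda^{3N/2}+1)\|\Xi(\lambda)\|_0\le\Lambda^b\|\Xi(\lambda)\|_0$. For $1/\Lambda\le\lambda\le1$, integration along a spanning forest of jump edges gives $\|F_G^\lambda\|_0\le C_\Lambda^{n(G)+1}$. This proves the first claim, if $\Theta\ge C_\Lambda$.

Let $S(\lambda)$ be the operator on $\cB$ given by the regular sets $S\ne\emptyset$. It does not involve the positions of the pins. By Lemma~\ref{lem:kernels}(iii), each $h_e$ has a classical expansion in $C^M$. When we multiply $|S|$ such expansions, the coefficients and the remainder are bounded by $C_\Lambda^{|S|}$. So \eqref{eq:small}, with a larger $C_\Lambda$, shows that $S(\lambda)$ is classical and that $\|S(0)\|\le\Lambda^{-M}$.

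If $S$ is not regular, then $T_S(x,u)=0$ unless $\delta/\lambda\le2|S|(1+|u|)$. Hence $\|T_S\|_M\le(2|S|\lambda/\delta)^M\|T_S\|_0$. We absorb $(2|S|)^M$ in $C_\Lambda^{|S|}$, sum as before and use the first claim. This gives \eqref{eq:zoom}.
\end{proof}

\noindent{\bf The local equations.}
So far we have not used the equation for $\psi$. Let $\eta(x)=\prod_j\eta_1(x_j)$, where $\eta_1\in C_0^\infty(\{|z|<3\})$ equals $1$ for $|z|\le2$.

\begin{lemma}\label{lem:local}
For each admissible $G$ there is a classical family $K_G(\lambda)$ of operators from $\cB$ to $C(\{|u|\le3\};H^{1/2}(\R^{3N}))$ such that
\[
 \eta F_G^\lambda=K_G(\lambda)\,\Xi(\lambda)\qquad\text{for }|u|\le3,\ \lambda\le\delta/20 .
\]
\end{lemma}

\begin{proof}
We apply $F_G[\,\cdot\,]$ to the equation for $\psi_\lambda$, using two rules. Both follow from \eqref{eq:F} on writing $k=\chi k+(1-\chi)k$. If $k$ is a jump kernel and $*_j$ is convolution in $x_j$, then
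\begin{equation}\label{eq:rule1}
 F_G[k*_jf](\cdot,u)=(\chi k)*_jF_G[f](\cdot,u)+F_{G^j}[f](\cdot,(u,0))\,.
\end{equation}
If $k$ is a potential kernel, then
\begin{equation}\label{eq:rule2}
 F_G[k(x_i-x_j)f](x,u)=F_{G+ij}[f]\big(x,(u,x_i-x_j)\big)+I(x,u)\,,
\end{equation}
where $I$ takes one of three forms.
\begin{enumerate}
\item If $\pi(i)=\pi(j)$, then $I=(\chi k)(x_i-x_j)F_G[f]$.
\item If $\pi(i)$ and $\pi(j)$ are different pins, then $I=(\chi k)(x_i-x_j+c)F_G[f]$ with $|c|\ge\delta/\lambda\ge20$. This vanishes for $|x|\le4$.
\item Otherwise the two vertices are different and one of them, say $v=\pi(j)$, is free. Substituting $y_v=y_{\pi(i)}+z_v$, and putting $z=0$ at the other vertices, we get
\[
 I=\int(\chi k)(x_i-x_j-z_v)\,F_{G/ij}[f](x+z_\pi,u+z_\cE)\,dz_v\,.
\]
\end{enumerate}

Let $\omega^\chi_j$ and $P_j^\chi$ be the operators with mass $\mu$ whose kernels are cut off by $\chi$. They have range $1$. By Lemma~\ref{lem:kernels}, $P_j^\chi$ is a classical family of bounded operators on $L^2$. To the term $P_iP_jW_{i,j}\psi_\lambda$ we apply \eqref{eq:rule1} for each projection and then \eqref{eq:rule2}, entry by entry. If the second term of \eqref{eq:rule1} is taken for some electron, this electron sits alone at a new free vertex, so that case (3) occurs. We obtain, for $|x|\le3$,
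\begin{equation}\label{eq:loc}
 \cL^\chi F_G^\lambda=g,\qquad
 \cL^\chi=\sum_j\omega_j^\chi+\sum_{\pi(i)=\pi(j)}P_i^\chi P_j^\chi\,(\chi W_{i,j})(x_i-x_j)\,.
\end{equation}
Here $g$ is the sum of $\lambda EF_G^\lambda$ and finitely many further terms. Up to constant matrices and factors $P^\chi$, each of these is of one of the following forms:
\begin{itemize}
\item $F^\lambda_{G^j}(x,(u,0))$, with a new edge of degree $4$;
\item $F^\lambda_{G^I+ij}(x,(u,0,x_i-x_j))$;
\item the integral in (3), for the diagram $G^I/ij$.
\end{itemize}
All these diagrams are admissible by Lemma~\ref{lem:adm}.

Each of the three expressions is a bounded linear map from $\cB$ to $C(\{|u|\le3\};L^2(\{|x|\le4\}))$. This is clear for the first. For the second, use $H^2\subset L^\infty$ in the variable of the new potential edge. For the third, use the Cauchy--Schwarz inequality in $z_v$ and $\chi k\in L^2(\R^3)$. Thus $\eta g$ is given by a classical family applied to $\Xi(\lambda)$.

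Let $\cL$ be the operator \eqref{eq:L} in which two particles belong to the same cluster when $\pi$ maps them to the same vertex. By \eqref{eq:loc},
\begin{equation}\label{eq:loc2}
 (\cL+1)(\eta F_G^\lambda)=\eta g+\eta F_G^\lambda+(\cL\eta-\eta\cL^\chi)F_G^\lambda\,.
\end{equation}
The last term only involves $F_G^\lambda$ on $\{|x|\le4\}$. We claim that $\cL\eta-\eta\cL^\chi$ is a classical family of bounded operators on $L^2$.

For the kinetic terms, $\omega_j^\chi$ with $\mu=0$ is a pseudodifferential operator of order one in $x_j$, so its commutator with $\eta$ is bounded. It differs from $|p_j|$, and from $\omega^\chi_j$ with mass $\mu$, by convolutions with integrable functions. The second of these has a classical expansion in $L^1$ by Lemma~\ref{lem:kernels}(iii).

For the potential terms, $(1-\chi)W_{i,j}$ is bounded. Put $A_j=P_j^0\eta_1(x_j)$ and $A_j'=\eta_1(x_j)P_j^\chi$, both being $1$ for a nucleus. Up to the remaining factors of $\eta$, we are left with
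\[
 (A_iA_j-A_i'A_j')\chi W_{i,j}=\big\{A_j(A_i-A_i')+A_i'(A_j-A_j')\big\}\chi W_{i,j}\,.
\]
If $P_j=1$ this is zero. Otherwise, with $k$ the kernel of $P$, the operator $A_j-A_j'$ has the kernel
\begin{multline*}
 (\chi k)(z-z';0)\big(\eta_1(z')-\eta_1(z)\big)+\big((1-\chi)k\big)(z-z';0)\,\eta_1(z')\\
 +\eta_1(z)\chi(z-z')\big(k(z-z';0)-k(z-z';\mu)\big).
\end{multline*}
It is $O(|z-z'|^{-2})$, and it has a classical expansion in the corresponding weighted supremum norm. Lemma~\ref{lem:hardy} now proves the claim.

By Assumption~\ref{as}(ii), $\cL+1$ has a bounded left inverse $H^{-1/2}\to H^{1/2}$. Since $\eta F_G^\lambda(\cdot,u)\in H^{1/2}$, we may apply it to \eqref{eq:loc2}. This defines $K_G(\lambda)$.
\end{proof}

\begin{lemma}\label{lem:A}
If $\Lambda$ and then $\Theta$ are large, there is a classical family $A(\lambda)$ on $\cB$ such that $A(0)$ is the sum of a compact operator and an operator of norm at most $\Lambda^{b-M}$, and
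\begin{equation}\label{eq:A}
 \|\Xi(\lambda/\Lambda)-A(\lambda)\Xi(\lambda)\|_M\le C(\lambda/\delta)^{M-b}\delta^{-b},\qquad0<\lambda\le\delta.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta(u)=\prod_e\eta_1(u_e)$. Let $J$ be convolution in $u$ with a smooth probability density supported in $\{|u|\le\Lambda^{-M}\}$. For $n(G)\le3M$ put
\[
 (Q\Xi)_G=J(\zeta\eta^2F_G),\qquad(\widetilde Q(\lambda)\Xi)_G=J\big(\zeta\eta\,K_G(\lambda)\Xi\big),
\]
and let all other components be zero. Define
\[
 A(\lambda)=D(1-Q)+S(\lambda)+D\widetilde Q(\lambda)\,.
\]
For $\lambda\le\delta/20$, \eqref{eq:A} follows from Lemmas~\ref{lem:zoom} and~\ref{lem:local}. For $\delta/20\le\lambda\le\delta$ it follows from $\|\Xi(\lambda)\|_0\le C\lambda^{-b}$.

The operator $\widetilde Q(0)$ has finitely many non-zero components. It maps bounded sets to sets of functions with fixed compact support, all of whose $u$-derivatives are bounded in $H^{1/2}$. It is therefore compact, by the theorems of Rellich and Arzel\`a--Ascoli.

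We claim that $\|D(1-Q)\|\le C_M\Lambda^{3N/2-M}$, with $C_M$ independent of $\Lambda$ and $\Theta$. The operator acts on each component separately. For $n(G)>3M$ the bound follows from \eqref{eq:deg}. For the finitely many other diagrams, $\deg G\ge0$, and we write
\[
 F-J(\zeta\eta^2F)=(1-\zeta\eta^2)F+(1-J)(\zeta\eta^2F)\,.
\]
After rescaling, the first term contributes to $\|\cdot\|_M$ only at points with $r=|x|+|u|\ge\Lambda$. There the ratio of the weights is $(1+r/\Lambda)^M(1+r)^{-M}\le(2/\Lambda)^M$. In the second term, consider a derivative $\partial_u^\beta$. If $|\beta_e|<M$ for all $e$, then $1-J$ gives a factor $C_M\Lambda^{-M}$. Otherwise $|\beta|\ge M$, and the rescaling gives a factor $\Lambda^{-M}$. This proves the claim.

Since $\|S(0)\|\le\Lambda^{-M}$, it suffices to take $\Lambda\ge C_M+1$.
\end{proof}

\noindent{\bf The spectral decomposition.}
We first remove the dependence of the operator on $\lambda$. Let $X(\lambda)=(\theta_\nu(\lambda)\Xi(\lambda))_\nu$, an element of a finite direct sum of copies of $\cB$. Then $\|X(\lambda)\|\le C\lambda^{-b}$. A product $\theta_\nu\theta_{\nu'}$ is either $\theta_{\nu+\nu'}$ or $O(\lambda^M)$. Also, $\theta_{(r,l,c)}(\lambda/\Lambda)$ equals $\Lambda^{-r}\theta_{(r,l,c)}(\lambda)$ plus a linear combination of the $\theta_{(r,l',c)}(\lambda)$ with $l'<l$. Hence \eqref{eq:A} gives
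\begin{equation}\label{eq:X}
 X(\lambda/\Lambda)=\mathcal AX(\lambda)+\epsilon(\lambda),\qquad\|\epsilon(\lambda)\|\le C(\lambda/\delta)^{M-b}\delta^{-b},
\end{equation}
where $\mathcal A$ is independent of $\lambda$ and $E$, and is block triangular with diagonal blocks $\Lambda^{-r}A(0)$.

Thus $\mathcal A$ is a compact perturbation of an operator with spectral radius at most $\Lambda^{b-M}$. Outside the closed disc of this radius, its spectrum consists of isolated eigenvalues of finite algebraic multiplicity. Choose $s\in(M-b-1,M-b)$ such that the circle of radius $\Lambda^{-s}$ misses the spectrum, for every cluster decomposition. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. It has finite rank, and for $n\ge0$
\[
 \|\mathcal A^n(1-\Pi)\|\le C\Lambda^{-ns},\qquad\|\mathcal A^{-n}\Pi\|\le C\Lambda^{ns},
\]
the inverse being taken on $\operatorname{Ran}\Pi$. For $\delta/\Lambda<\lambda_0\le\delta$ put
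\[
 \xi(\lambda_0)=\Pi X(\lambda_0)+\sum_{n\ge0}\mathcal A^{-n-1}\Pi\,\epsilon(\lambda_0\Lambda^{-n})\,.
\]
The series converges, because $s<M-b$, and $\|\xi(\lambda_0)\|\le C\delta^{-b}$. Iterating \eqref{eq:X} separately on the ranges of $\Pi$ and $1-\Pi$, we find
\begin{equation}\label{eq:Xn}
 \|X(\lambda_0\Lambda^{-n})-\mathcal A^n\xi(\lambda_0)\|\le C\Lambda^{-ns}\delta^{-b},\qquad n\ge0 .
\end{equation}

Let $\mathrm{ev}$ be the bounded map which takes the component with $\nu=(0,0,0)$ and $G=G_0$ and restricts it to $B$. Put $\mathcal N=\mathrm{ev}(\operatorname{Ran}\Pi)\subset L^2(B)$. Define $g:(0,\infty)\to\mathcal N$ by $g(\lambda_0\Lambda^{-n})=\mathrm{ev}(\mathcal A^n\xi(\lambda_0))$, $n\in\mathbb Z$. By \eqref{eq:G0} and \eqref{eq:Xn},
\begin{equation}\label{eq:g}
 \|\psi(\ba+\lambda\,\cdot)-g(\lambda)\|_{L^2(B)}\le C(\lambda/\delta)^s\delta^{-b},\qquad0<\lambda\le\delta .
\end{equation}
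If $\sum_jq_jz^j$ is the characteristic polynomial of $\mathcal A$ on $\operatorname{Ran}\Pi$, then
\begin{equation}\label{eq:rec}
 \sum_jq_j\,g(\lambda\Lambda^{-j})=0\qquad\text{for all }\lambda>0 .
\end{equation}
All roots of this polynomial have modulus larger than $\Lambda^{-s}$. So $q_0\neq0$, and a solution of \eqref{eq:rec} which is $O(\lambda^s)$ as $\lambda\to0$ vanishes.

For $0<\sigma\le1$, the function $\lambda\mapsto g(\sigma\lambda)-g(\lambda)(\sigma\,\cdot)\in L^2(B)$ is such a solution, by \eqref{eq:g}. Hence there is $\Phi\in L^2_{\rm loc}(\R^{3N})$ with $g(\lambda)=\Phi(\lambda\,\cdot)|_B$ for all $\lambda>0$. It satisfies \eqref{eq:prop1} and \eqref{eq:prop2}, and it belongs to
\[
 \Big\{\Phi\in L^2_{\rm loc}\ \Big|\ \sum_jq_j\Phi(\Lambda^{-j}\,\cdot)=0,\ \ \Phi(\lambda\,\cdot)|_B\in\mathcal N\text{ for all }\lambda>0\Big\}.
\]
This space is dilation invariant. Since $q_0\ne0$, an element which vanishes on $B$ vanishes on $\Lambda B$, and hence everywhere. So its dimension is at most $\dim\mathcal N$. Let $\cQ$ be the sum of these spaces over all cluster decompositions. As $M$ was arbitrary, Proposition~\ref{prop:scale} is proved.\qed

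\section{The nested collisions}\label{sec:nested}

We now derive Theorem~\ref{thm:joint} from \eqref{eq:main}. The essential points are that \eqref{eq:main} is uniform in $\ba$ and that $b$ does not depend on $s$. No further use is made of the equation. In particular, differentiability parallel to the collision planes, which is the main tool in \cite{FS}, appears here as a consequence of the expansion.

Constants may now depend on $\psi$ and on the nuclear positions. Let $q_s$ be the minimal polynomial of $x\cdot\nabla$ on $\bigoplus_{\re\gamma\le s}\cP_\gamma$. Its roots lie in $\Gamma$.

\medskip\noindent{\bf Proof of (i).}
Let $x_0\notin\Sigma$ and $\delta_0=\delta(x_0)$. For $|x-x_0|<\delta_0/10$ we have $x\notin\Sigma$ and $\delta_0/2\le\delta(x)\le2\delta_0$. Given $\beta$, choose $\phi\in C_0^\infty(B)$ with $\int z^\beta\phi=\beta!$ and with all other moments of order at most $|\beta|$ equal to zero. Put
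\[
 U(t,x)=\int\psi(x+t\delta_0z)\,\phi(z)\,dz,\qquad0<t\le1/2 .
\]
Applying $q_s(t\partial_t)$ replaces $\phi$ by a test function which annihilates all $\cP_\gamma$ with $\re\gamma\le s$. So \eqref{eq:main} gives $|q_s(t\partial_t)U|\le Ct^s\delta_0^{-b}$. Take $s>|\beta|+1$. By Lemma~\ref{lem:ode}, $U$ has an expansion in $t$ up to an order larger than $|\beta|$, with coefficients which are continuous in $x$ and bounded by $C\delta_0^{-b}$.

On the other hand, Taylor's formula gives $U=(t\delta_0)^{|\beta|}\partial^\beta\psi+O(t^{|\beta|+1})$ as a distribution in $x$. Thus $\delta_0^{|\beta|}\partial^\beta\psi$ is the coefficient of $t^{|\beta|}$, which proves (i).

\medskip\noindent{\bf Proof of (ii).}
Fix a compact neighbourhood in $\Omega$ of the closure of $\Omega'$. All estimates below are locally uniform in its interior. Put
\[
 \lambda_0=1,\qquad\lambda_i=t_1\cdots t_i,\qquad\ba_i=y_0+\lambda_1y_1+\dots+\lambda_iy_i .
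\]
Let $f\in\mathcal D$, and let $Y_r$ be the first plane of the chain on which $f$ does not vanish identically. If $t_*$ is small, the definition of $\Omega$ shows that $f(\ba_i)=0$ for $i<r$ and $|f(\ba_i)|\ge c\lambda_r$ for $i\ge r$. Hence $\delta(\ba_i)\ge c\lambda_i$ and $\ba_k\notin\Sigma$. By (i), $\Psi$ is smooth.

Write $D_i=t_i\partial_{t_i}$. From \eqref{eq:Psi},
\begin{equation}\label{eq:Euler}
 D_i\Psi=\sum_{r\ge i}y_r\cdot\nabla_{y_r}\Psi\,.
\end{equation}
We apply \eqref{eq:main} at the point $\ba_{i-1}$, with $\lambda=C\lambda_i$. In the variable $y_k$, the remainder has $L^2$-norm at most
\[
 C(\lambda_i/\lambda_k)^{3N/2}\,t_i^s\,\lambda_{i-1}^{-b}\le Ct_i^s\lambda_k^{-2b}.
\]
The terms of the expansion are annihilated by $q_s(D_i)$. By \eqref{eq:Euler} we conclude that
\begin{equation}\label{eq:weak}
 q_s(D_i)\Psi=O(t_i^s\lambda_k^{-2b})\quad\text{in }H^{-\deg q_s}_{\rm loc}\text{ with respect to }(y_i,\dots,y_k).
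\end{equation}

Let $b_i=2b+k-i$. We prove by downward induction on $i$ that
\begin{equation}\label{eq:Si}
 \partial^\beta\Psi=O(\lambda_k^{-b_i})\quad\text{for all derivatives $\partial^\beta$ in }y_i,\dots,y_k .
\end{equation}
For $i=k$ this follows from (i). Assume it for some $i\ge1$. By \eqref{eq:Euler}, $q_s(D_i)\Psi$ satisfies the same bounds. We interpolate between these and \eqref{eq:weak}, and use Sobolev's embedding. This gives, for all $s$ and all derivatives in $y_i,\dots,y_k$,
\begin{equation}\label{eq:half}
 \partial^\beta q_s(D_i)\Psi=O(t_i^{s/2}\lambda_k^{-b_i})\,.
\end{equation}

Let $\partial'$ be a derivative of order $n$ in $y_{i-1}$. Since $\vec Y_{i-1}\subset\vec Y_i$, we can take the derivative $\partial''$ in the same directions with respect to $y_i$. Then
\[
 U:=\partial''\partial^\beta\Psi=t_i^n\,\partial'\partial^\beta\Psi\,.
\]
Write $\lambda_k=t_i\hat\lambda$, and take $s>2n+2$. By \eqref{eq:Si}, \eqref{eq:half} and Lemma~\ref{lem:ode}, $U$ has an expansion in $t_i$ up to an order larger than $n-b_i$. Its coefficients are continuous in $y$, and they and the constant in the remainder are $O(\hat\lambda^{-b_i})$.

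By \eqref{eq:Si} again, $U=O(t_i^{n-b_i})$ as a distribution in $y_{i-1}$, the other variables being fixed. So the terms with $\re\gamma<n-b_i$ vanish. Allowing for logarithms, we get $U=O(t_i^{n-b_i-1}\hat\lambda^{-b_i})$. Thus $\partial'\partial^\beta\Psi=O(\lambda_k^{-b_i-1})$, which completes the induction.

Now \eqref{eq:Si} holds for all derivatives in $y$, and by \eqref{eq:Euler} also for those by the $D_j$. Interpolating once more with \eqref{eq:weak}, we get \eqref{eq:half} for all these derivatives, with $b_0$ in place of $b_i$. Let $I\subset\{1,\dots,k\}$. We use this bound for each $i\in I$ and take the geometric mean. It follows that for every $\tau$ there is a polynomial $q=q_{s'}$, with $s'$ large, such that
\begin{equation}\label{eq:ann}
 \partial_y^\beta D^\nu\prod_{i\in I}q(D_i)\Psi=O\Big(\prod_{i\in I}t_i^{\tau}\prod_{i\notin I}t_i^{-b_0}\Big)\quad\text{for all }\beta,\nu,I,
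\end{equation}
where $D^\nu=D_1^{\nu_1}\cdots D_k^{\nu_k}$.

Given $s$, choose $\tau>s$ such that no point of $\Gamma$ has its real part in $(s,\tau]$. Apply Lemma~\ref{lem:ode} in the variable $t_1$. It writes $\Psi$ as a sum of terms $t_1^\gamma\log^lt_1\,c_{\gamma,l}$ and a remainder $t_1^sc$. By linearity, the functions $c_{\gamma,l}$ and $D_1^jc$ again satisfy \eqref{eq:ann} in the remaining variables, uniformly in $t_1$. Repeating this for $t_2,\dots,t_k$ proves (ii).

\medskip\noindent{\bf Proof of (iii).}
For $Y=\R^{3N}$ this follows from (i) and Taylor's formula. Otherwise apply (ii) to the chain $Y\subsetneq\R^{3N}$. By uniqueness, $\Phi_{\gamma,y_0}(y_1)$ is the coefficient of $t_1^\gamma$ in the expansion of $\psi(y_0+t_1y_1)$. It is therefore smooth on $Y^\circ\times\Omega_1$. The set $\Omega_1$ has full measure, so every linear functional on the finite-dimensional space $\cP_\gamma$ is integration against a function in $C_0^\infty(\Omega_1)$. This proves (iii), and completes the proof of Theorem~\ref{thm:abstract}.\qed

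\appendix
\section{Auxiliary results on kernels and expansions}

We collect three standard facts which were used above.

\begin{lemma}\label{lem:kernels}
Let $k$ be one of the kernels of Section~\ref{sec:scale}, and let $0\le\mu\le m$.
\begin{enumerate}
\item[(i)] For $z\ne0$, $k$ is smooth, $k(\Lambda z;\mu/\Lambda)=\Lambda^{-d_k}k(z;\mu)$, and $|k(z;0)|\le C|z|^{-d_k}$. If $d_k=3$, convolution with $\chi k(\cdot;0)$ is bounded on $L^2$.
\item[(ii)] All derivatives of $(1-\chi)k$ are bounded. They are integrable if $d_k=4$, or if $d_k=3$ and $\mu>0$. The bounds are locally uniform in $\mu$.
\item[(iii)] The distribution $k(\cdot;\mu)-k(\cdot;0)$ is a locally integrable function, and for every $M$ it equals
\[
 \sum_{r=1}^M\mu^r\big(k_r+k_r'\log\mu\big)+O(\mu^M)\,.
\]
This holds in the norm $\sup_{|z|\le1}|z|^2|\cdot|$, and in $C^M$ on compact subsets of $\R^3\setminus\{0\}$.
\end{enumerate}
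\end{lemma}

\begin{proof}
For the potentials there is nothing to prove. The kernel of $(p^2+\mu^2)^{-1/2}$ is
\[
 g_\mu(z)=\frac{\mu K_1(\mu|z|)}{2\pi^2|z|}=\frac1{2\pi^2|z|^2}+\mu^2f_1(\mu^2|z|^2)+\mu^2\log(\mu|z|)\,f_2(\mu^2|z|^2),
\]
where $K_1$ is the modified Bessel function and $f_1,f_2$ are entire. For $\mu>0$ it decays exponentially, with all its derivatives. The jump kernels are $(-\Delta+\mu^2)g_\mu$ and linear combinations of $\partial_jg_\mu$, $\mu g_\mu$ and the Dirac measure. Since $g_\mu-g_0$ has only a logarithmic singularity, its derivatives of order at most two are functions which are $O(|z|^{-2})$. Statements (ii) and (iii), and the first part of (i), can now be read off. Finally, the Fourier transform of $\chi k(\cdot;0)$, for $d_k=3$, is the convolution of $\hat\chi$ with a bounded function.
\end{proof}

\begin{lemma}\label{lem:hardy}
Let $T$ be an integral operator in $x_j$ whose kernel is bounded by $|z-z'|^{-2}$. Then $T|x_i-x_j|^{-1}$ and $T|x_j|^{-1}$ are bounded on $L^2(\R^{3N})$ by a universal constant.
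\end{lemma}

\begin{proof}
The kernel of $T$ is dominated by that of $2\pi^2|p_j|^{-1}$. By Hardy's inequality, $\||p|^{-1}|x-a|^{-1}\|\le2$ for all $a\in\R^3$.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $q$ be a non-zero polynomial, and let $\tau\in\R$ not be the real part of a root. Let $U$ be smooth on $(0,t_*]$, with $|q(t\partial_t)U|\le Kt^\tau$ and $|(t\partial_t)^jU(t_*)|\le K$ for $j<\deg q$. Then
\[
 U(t)=\sum_{\gamma,l}c_{\gamma,l}\,t^\gamma\log^lt+O(Kt^\tau),\qquad|c_{\gamma,l}|\le CK .
\]
The sum is over the roots $\gamma$ with $\re\gamma<\tau$ and over $l$ smaller than their multiplicities. The coefficients are unique and linear in $U$. If $U$ is smooth in further parameters and the hypotheses hold locally uniformly, then the coefficients are continuous in these parameters.
\end{lemma}

\begin{proof}
Invert the factors $t\partial_t-\gamma$ of $q$ one at a time. Use $f\mapsto\int_0^t(t/t')^\gamma f(t')\,dt'/t'$ if $\re\gamma<\tau$, and the same integral starting from $t_*$ if $\re\gamma>\tau$. This gives a solution $U_1$ of $q(t\partial_t)U_1=q(t\partial_t)U$ with $(t\partial_t)^jU_1=O(Kt^\tau)$ for $j<\deg q$. The difference $U-U_1$ is a combination of the functions $t^\gamma\log^lt$, determined by its derivatives at $t_*$. The terms with $\re\gamma>\tau$ go into the remainder. Continuity follows by dominated convergence.
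\end{proof}

\end{document}
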